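\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}

\title{Dixmier's problem on separable Hilbert spaces and for II$_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Farah and Katsura showed that locally matricial C*-algebras which are not approximately matricial exist exactly in the densities $\kappa\ge\aleph_2$. We determine all possible pairs of density and representation density of such algebras, and realize every pair by a crossed product of a UHF algebra. In particular, an example exists on a separable Hilbert space if and only if the continuum hypothesis fails. This answers a question of Takesaki and a question of Farah and Katsura. We also construct, in every density $\kappa\ge\aleph_2$, an example whose tracial closure is an injective II$_1$ factor with no weakly dense directed family of finite-dimensional subalgebras. If $\kappa\geq\aleph_n$, all its subsets of size less than $\aleph_n$ can be made to lie in approximately matricial subalgebras. Finally, the limit of a sequence of AF algebras need not be AF, which answers a question of Bice and Koszmider.
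\end{abstract}

\maketitle

\section{Introduction}

A C*-algebra is \emph{UHF} if it is a tensor product of full matrix algebras. It is \emph{AM} if it has a directed family of full matrix subalgebras with dense union. It is \emph{LM} if each finite subset can be approximated arbitrarily well from within a full matrix subalgebra. Replacing ``full matrix'' by ``finite-dimensional'' in the last two definitions gives \emph{AF} and \emph{LF}. We write $\chi(B)$ for the norm density of $B$, and $\chi_r(B)$ for the least density of a Hilbert space on which $B$ acts faithfully.

We call a II$_1$ factor $M$ \emph{hyperfinite} if it has a directed family of finite-dimensional $*$-subalgebras with weakly dense union. Its \emph{density} is that of $L^2(M)$.

\subsection*{Previous results}
For separable unital algebras, UHF, AM and LM coincide \cite{Gl}. Dixmier \cite{Di} asked whether they coincide in general. The main theorem of Farah and Katsura \cite[Theorem 1.3]{FK} says:
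\begin{enumerate}
\item LM and AM are equivalent in density at most $\aleph_1$;
\item in every density $\kappa\ge\aleph_2$ there is a unital LM algebra that is not AM;
\item in every density $\kappa\ge\aleph_1$ there is a unital AM algebra that is not UHF.
\end{enumerate}
Part (3) has been strengthened considerably. All possible pairs $(\chi,\chi_r)$ occur \cite[Theorem 7.17]{FK}, there are $2^\kappa$ nonisomorphic AM algebras in each uncountable density $\kappa$ \cite{FK2}, and there are tensorially prime simple AF algebras \cite{Su}. This paper concerns part (2), where the best results known to me are the following.

The examples in (2) have $\chi_r=\chi$. Takesaki asked whether there is an example on a separable Hilbert space \cite[Problem 7.19]{FK}. By (1), there is none under the continuum hypothesis. Bice and Koszmider \cite{BK} constructed an LF, non-AF subalgebra of $B(\ell^2)$, assuming a Canadian tree and a Boolean embedding of $\mathcal P(\omega_1)$ into $\mathcal P(\N)/\mathrm{Fin}$. Their algebra is scattered and is not LM, and they record that even the consistency of a positive answer to Takesaki's question is unresolved. They also ask whether AF algebras are closed under inductive limits of length $\omega_1$, or even $\omega$.

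The examples in (2) are cocycle crossed products. Farah and Katsura asked for one that is an ordinary crossed product of a unital AM or UHF algebra by a discrete group \cite[Problem 6.15]{FK}.

For II$_1$ factors, injectivity is equivalent to local approximation by finite-dimensional subalgebras \cite{Co,El}. Injective II$_1$ factors are hyperfinite in density $\aleph_0$ \cite{MvN,Co} and, by a theorem of Suzuki \cite[Proposition 4.2]{Su}, in density $\aleph_1$. I know of no earlier counterexample in any density.

\subsection*{New results}
All results are proved in ZFC. The first is the exact two-cardinal form of (1) and (2).

\begin{main}\label{A}
For infinite cardinals $\kappa$ and $\nu$, the following are equivalent.
\begin{enumerate}
\item[(a)] There is an LM algebra $B$ that is not AM, with $\chi(B)=\kappa$ and $\chi_r(B)=\nu$.
\item[(b)] $\kappa\ge\aleph_2$ and $\nu\le\kappa\le2^\nu$.
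\end{enumerate}
If \textup{(b)} holds, one can take $B=(\bigotimes_\nu M_2)\rtimes\Gamma$ for a discrete metabelian group $\Gamma$. This algebra has a faithful irreducible representation on $\ell^2(\nu)$, and $B\otimes A$ is not AF for any nonzero C*-algebra $A$.
\end{main}

This solves \cite[Problem 6.15]{FK}. The case $\nu=\aleph_0$ settles Takesaki's question.

\begin{cor}
There is an LM, non-AM algebra faithfully represented on a separable Hilbert space if and only if $2^{\aleph_0}>\aleph_1$. In that case a crossed product of the CAR algebra is an example.
\end{cor}

The second theorem shows that the failure in (2) can persist in the weak topology, and that it can be invisible below any given $\aleph_n$.

\begin{main}\label{B}
Let $n\ge2$ be an integer and let $\kappa\ge\aleph_n$. There is a unital LM algebra $B$ with $\chi(B)=\kappa$ such that:
\begin{enumerate}
\item[(a)] every subset of $B$ of size less than $\aleph_n$ lies in a unital AM subalgebra;
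\item[(b)] $B$ is the union of an increasing $\omega_1$-chain of unital AM subalgebras;
\item[(c)] the weak closure of $B$ in its tracial representation is an injective II$_1$ factor of density $\kappa$ that is not hyperfinite. In particular, $B$ is not AF.
\end{enumerate}
\end{main}

Together with the theorems of Connes and Suzuki, this gives a sharp threshold.

\begin{cor}
Let $\kappa$ be infinite. All injective II$_1$ factors of density $\kappa$ are hyperfinite if and only if $\kappa\le\aleph_1$.
\end{cor}

Theorem \ref{B} answers the question of Bice and Koszmider for limits of length $\omega_1$. The next theorem answers it for length $\omega$.

\begin{main}\label{C}
There is an increasing sequence of AF algebras whose inductive limit has density $\aleph_2$ and is not AF.
\end{main}

Section \ref{sec:Z} gives a partial answer to the remaining problem of \cite{FK}, Problem 3.3.

The idea of selecting elements with disjoint information and then examining the longest word in a polynomial relation comes from \cite[\S6]{FK}. The main new ingredients are a group of functions with boundary conditions, which replaces the uncountable tensor product used there, and a trace argument, which replaces invertibility in the II$_1$ setting.

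\section{Preliminaries}

A \emph{symmetry} is a self-adjoint unitary. Two anticommuting symmetries generate a copy of $M_2$. Finitely many commuting unital full matrix subalgebras generate a full matrix algebra. Tensor products of C*-algebras are minimal.

A $*$-algebra is \emph{locally finite} if each finite subset generates a finite-dimensional $*$-algebra. Thus a C*-algebra is AF exactly when it has a dense locally finite $*$-subalgebra. Every element of such a subalgebra is \emph{algebraic}, that is, a root of a nonzero complex polynomial.

A unital LM algebra is simple and nuclear and has a unique tracial state. We also use the following facts.
\begin{enumerate}
\item[(F1)] An algebra that is LM and AF is AM \cite[Proposition 5.2]{FK}.
\item[(F2)] In a separable AF algebra, each increasing sequence of finite-dimensional subalgebras lies in a dense locally finite $*$-subalgebra \cite[Lemma 5.3]{FK}.
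\item[(F3)] If $L$ is a dense locally finite $*$-subalgebra of $A$ and $p\in A$ is a projection, then $ypy^*\in L$ for unitaries $y$ arbitrarily close to $1$ \cite[Lemma 5.1]{FK}. Here $y$ lies in $A$, or in its unitization if $A$ is nonunital.
\item[(F4)] $\chi_r(A)\le\chi(A)\le2^{\chi_r(A)}$, and $\chi_r(\bigotimes_\nu M_2)=\nu$ for infinite $\nu$ \cite[Lemma 7.4 and Corollary 7.7]{FK}.
\end{enumerate}

For Hilbert spaces $H_i$ with unit vectors $\Omega_i$, we write $\bigotimes_i(H_i,\Omega_i)$ for the usual infinite tensor product. Unitaries $T_i$ with $T_i\Omega_i=\Omega_i$ define a unitary $\bigotimes_iT_i$ on it, and such unitaries multiply factor by factor.

\section{Proof of Theorem \ref{A}}

The implication (a)$\Rightarrow$(b) follows from (1) of the introduction and (F4). Assume (b).

\subsection*{An approximation lemma}
Let $D=\langle s,t\mid s^2=t^2=1\rangle$ be the infinite dihedral group. For even $n$, define $\rho_n\colon D\to M_n$ on the basis $(\delta_j)_{j\in\Z/n\Z}$ as follows. The matrix $\rho_n(s)$ exchanges $\delta_j$ and $\delta_{j+1}$ for every even $j$, and $\rho_n(t)$ does so for every odd $j$.

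The next lemma is a form of Berg's technique \cite{Be}. That dihedral crossed products can be AF goes back to Kumjian and Blackadar \cite{Km,Bl}.

\begin{lemma}\label{berg}
Let $S,T$ be symmetries in a unital C*-algebra $C$, and let $n$ be even. There is a unitary $W\in M_n\otimes C$ such that
\begin{align*}
\|\rho_n(s)\otimes S-W(\rho_n(s)\otimes1)W^*\|&\le 2\pi/n,\\
\|\rho_n(t)\otimes T-W(\rho_n(t)\otimes1)W^*\|&\le 2\pi/n.
\end{align*}
\end{lemma}

\begin{proof}
Put $R_j=S$ for even $j$ and $R_j=T$ for odd $j$. Define $G_0=1$ and $G_{j+1}=R_jG_j$. The word $G_{n-1}=STS\cdots S$ is a palindrome, so it is a symmetry. Hence $G_n^*=G_{n-1}T=e^{i\pi p}e^{i\pi q}$ for some projections $p,q\in C$. For $0\le j\le n$ put
\[
c_j=e^{i\pi jp/n}e^{i\pi jq/n},\qquad W_j=G_jc_j.
\]
Then $W_0=W_n=1$, and
\[
\|R_j-W_{j+1}W_j^*\|=\|R_jW_j-W_{j+1}\|=\|c_j-c_{j+1}\|\le2\pi/n.
\]
Take $W=\operatorname{diag}(W_0,\dots,W_{n-1})$. Each of the two differences in the statement is a direct sum of $2\times2$ blocks with zero diagonal. The off-diagonal entries of a block are $R_j-W_{j+1}W_j^*$ and its adjoint.
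\end{proof}

\subsection*{The group}
Fix disjoint sets $X,Y$ with $|X|=\aleph_1$ and $|Y|=\kappa$. Give $K=\{0,1\}^X\times\{0,1\}^Y$ the product topology. Let $\Gamma$ be the group, under pointwise multiplication, of locally constant functions $f\colon K\to D$ such that
\begin{equation}\label{boundary}
f(\xi,0)\in\{1,s\}\quad\text{and}\quad f(0,\eta)\in\{1,t\}\qquad\text{for all }\xi,\eta.
\end{equation}
Since $D$ is metabelian, $\Gamma$ is metabelian and hence amenable. It contains the elements
\[
g_x(\xi,\eta)=s^{\xi(x)}\quad(x\in X),\qquad g_y(\xi,\eta)=t^{\eta(y)}\quad(y\in Y).
\]

For $F\subseteq X\cup Y$, let $\Gamma_F$ be the subgroup of functions depending only on the coordinates in $F$. By compactness, $\Gamma$ is the directed union of the $\Gamma_F$ with $F$ finite. In particular $|\Gamma|=\kappa$.

For finite $F$, the coordinates in $F$ partition $K$ into finitely many nonempty clopen \emph{cells} $P$, and
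\begin{equation}\label{cells}
\Gamma_F=\prod_PD_P,\qquad D_P\in\{D,\langle s\rangle,\langle t\rangle,\{1\}\}.
\end{equation}
Here $D_P$ is determined by which of the two sets $\{\eta=0\}$ and $\{\xi=0\}$ meet $P$. For $d\in D_P$, let $d^P\in\Gamma_F$ be equal to $d$ on $P$ and to $1$ elsewhere. The elements $d^P$ with $d\in\{s,t\}\cap D_P$ generate $\Gamma_F$.

\subsection*{The action}
The Hewitt--Marczewski--Pondiczery theorem \cite[2.3.15]{En} says that a product of at most $2^\nu$ spaces of density at most $\nu$ has density at most $\nu$. So $K$ has a dense family $(k_\beta)_{\beta<\nu}$, with repetitions allowed. Let $I=\nu\times\{1,2,\dots\}$. For $i=(\beta,m)\in I$ put $k_i=k_\beta$, $n_i=2^m$ and $U_i=M_{n_i}$. Define
\[
U=\bigotimes_{i\in I}U_i\cong\bigotimes_\nu M_2,\qquad
\alpha_f=\bigotimes_{i\in I}\Ad\rho_{n_i}(f(k_i)),\qquad
B=U\rtimes_\alpha\Gamma.
\]
The full and reduced crossed products agree. Let $\lambda_f$ denote the canonical unitaries. For finite $J\subseteq I$ put $U_J=\bigotimes_{i\in J}U_i$ and $\rho_J(f)=\bigotimes_{i\in J}\rho_{n_i}(f(k_i))\in U_J$.

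\begin{prop}
$B$ is LM.
\end{prop}

\begin{proof}
Fix finite sets $J\subseteq I$ and $F\subseteq X\cup Y$, and fix $\e>0$. It suffices to find a full matrix subalgebra that contains $U_J$ and has distance less than $\e$ from $\lambda_{d^P}$ for each of the above generators $d^P$ of $\Gamma_F$. Indeed, every finite subset of $B$ is approximated by polynomials in these elements, for suitable $J$ and $F$.

For each cell $P$ choose $i(P)\notin J$ with $k_{i(P)}\in P$ and $2\pi/n_{i(P)}<\e$. Let $J'$ consist of $J$ and all the $i(P)$. The unitaries
\[
\mu_f=\rho_{J'}(f)^*\lambda_f
\]
commute with $U_{J'}$. Therefore $\mu_f\mu_g=\rho_{J'}(g)^*\mu_f\lambda_g=\mu_{fg}$. Put
\[
C_P=C^*(\mu_{d^P}:d\in D_P),\qquad Q_P=C^*(U_{i(P)},C_P)\cong U_{i(P)}\otimes C_P.
\]
By \eqref{cells}, the algebras $Q_P$ commute with one another and with $U_J$. Since $k_{i(P')}\notin P$ for $P'\ne P$, we have
\begin{equation}\label{factor}
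\lambda_{d^P}=\rho_J(d^P)\cdot\big(\rho_{n_{i(P)}}(d)\otimes\mu_{d^P}\big).
\end{equation}
The first factor lies in $U_J$ and the second in $Q_P$.

Apply Lemma \ref{berg} in $Q_P$ with $S=\mu_{s^P}$ and $T=\mu_{t^P}$, using $S=1$ if $s\notin D_P$ and $T=1$ if $t\notin D_P$. We obtain a unital full matrix algebra $N_P=W(U_{i(P)}\otimes1)W^*\subseteq Q_P$. Its distance from the second factor in \eqref{factor} is less than $\e$ for $d\in\{s,t\}\cap D_P$. The commuting algebras $U_J$ and $N_P$ generate the required full matrix algebra.
\end{proof}

\begin{prop}
We have $\chi(B)=\kappa$ and $\chi_r(B)=\nu$, and $B$ has a faithful irreducible representation on $\ell^2(\nu)$.
\end{prop}

\begin{proof}
The algebra $B$ is generated by $\kappa$ elements, and $\|\lambda_f-\lambda_g\|\ge1$ for $f\ne g$. So $\chi(B)=\kappa$.

Let $\Omega_i\in\C^{n_i}$ be the normalized constant vector, which is fixed by all permutation matrices. The space $H=\bigotimes_i(\C^{n_i},\Omega_i)$ has dimension $\nu$, and $U$ acts irreducibly on it. The representation $f\mapsto\bigotimes_i\rho_{n_i}(f(k_i))$ of $\Gamma$ on $H$ implements $\alpha$. This covariant pair gives an irreducible representation of $B$, which is faithful because $B$ is simple. Finally $\chi_r(B)\ge\chi_r(U)=\nu$ by (F4).
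\end{proof}

\begin{prop}
$B\otimes A$ is not AF for any nonzero C*-algebra $A$.
\end{prop}

\begin{proof}
First let $A$ be unital. Put $U'=U\otimes A$ and $B'=B\otimes A=U'\rtimes\Gamma$. We show that every dense subalgebra $L$ of $B'$ contains a nonalgebraic element.

For $z\in X\cup Y$ choose $b_z\in L$ with $\|b_z-\lambda_{g_z}\|<1$. Choose a countable set $F_z\subseteq X\cup Y$ such that $b_z$ lies in the closed span of $\{a\lambda_f:a\in U',\ f\in\Gamma_{F_z}\}$. Since $|Y|>|X|=\aleph_1$, we can pick
\[
y\in Y\setminus\bigcup_{x'\in X}F_{x'},\qquad\text{and then}\qquad x\in X\setminus F_y.
\]
Define a homomorphism $\theta\colon\Gamma\to D$ by $\theta(f)=f(1_{\{x\}},1_{\{y\}})$. Then $\theta(g_x)=s$ and $\theta(g_y)=t$. If $f\in\Gamma_{F_x}$, then $\theta(f)=f(1_{\{x\}},0)$ because $y\notin F_x$. If $f\in\Gamma_{F_y}$, then likewise $\theta(f)=f(0,1_{\{y\}})$. So \eqref{boundary} gives
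\begin{equation}\label{degrees}
\theta(\Gamma_{F_x})\subseteq\{1,s\},\qquad\theta(\Gamma_{F_y})\subseteq\{1,t\}.
\end{equation}

For $d\in D$, let $B'_d$ be the closed span of the elements $a\lambda_f$ with $\theta(f)=d$. Then $B'_dB'_{d'}\subseteq B'_{dd'}$. Let $\Phi_1$ be the canonical conditional expectation onto $B'_1=U'\rtimes\ker\theta$. Put $\Phi_d(b)=\Phi_1(b\lambda_f^*)\lambda_f$, where $\theta(f)=d$. Then $\Phi_d$ is a contractive projection onto $B'_d$, and it vanishes on $B'_{d'}$ for $d'\ne d$.

By \eqref{degrees},
\[
b_x=\Phi_1(b_x)+\Phi_s(b_x),\qquad b_y=\Phi_1(b_y)+\Phi_t(b_y).
\]
Since $\|\Phi_s(b_x)-\lambda_{g_x}\|=\|\Phi_s(b_x-\lambda_{g_x})\|<1$, the element $\Phi_s(b_x)$ is invertible. So is $\Phi_t(b_y)$. For $N\geq1$, the element $(st)^N$ is not a product of fewer than $2N$ of the letters $s,t$. Therefore
\[
\Phi_{(st)^N}\big((b_xb_y)^k\big)=
\begin{cases}
0,&0\le k<N,\\
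\big(\Phi_s(b_x)\Phi_t(b_y)\big)^N\ne0,&k=N.
\end{cases}
\]
Thus $b_xb_y\in L$ is not algebraic.

Now let $A\neq0$ be arbitrary, and suppose $B\otimes A$ is AF. It then contains a nonzero projection. Since $B$ is LM, approximation and functional calculus give a nonzero projection $p\in M_k\otimes A$ for some $k$. Matrix algebras over AF algebras are AF, and by (F3) so are corners of AF algebras. Hence $B\otimes p(M_k\otimes A)p$ is AF, contradicting the unital case.
\end{proof}

The three propositions prove Theorem \ref{A}. \qed

\section{Proof of Theorem \ref{B}}

A \emph{linear hypergraph} consists of an infinite set $V$ and a family $E$ of finite subsets of $V$, called edges. Each edge has at least two elements, and two distinct vertices lie in at most one edge. Call $E_0\subseteq E$ \emph{orientable} if there is a map $c\colon E_0\to V$ with countable fibres such that $c(e)\in e$ for all $e$.

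We attach an LM algebra to every linear hypergraph, generalizing the construction in \cite[\S6]{FK}, and prove the following.

\begin{theorem}\label{hyper}
For every linear hypergraph $(V,E)$, the algebra $B$ constructed below is unital and LM. Let $M$ be its weak closure in the tracial representation. Both $B$ and $M$ have density $|V|$, and the following are equivalent:
\begin{enumerate}
\item[(i)] $E$ is orientable;
\item[(ii)] $B$ is AM;
\item[(iii)] $M$ is hyperfinite;
\item[(iv)] $M$ has a weakly dense $*$-subalgebra consisting of algebraic elements.
\end{enumerate}
\end{theorem}

\subsection*{The construction}

\begin{lemma}\label{gadget}
For $n\ge2$, the CAR algebra contains nonscalar symmetries $v_1,\dots,v_n$ such that:
\begin{enumerate}
\item[(a)] some state takes the value $1$ on every $v_j$;
\item[(b)] any $n-1$ of them generate a finite group;
\item[(c)] for each $N\ge1$, the element $(v_n\cdots v_1)^N$ is not in the linear span $\mathcal S_N$ of the words of length less than $nN$ in $v_1,\dots,v_n$.
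\end{enumerate}
\end{lemma}

\begin{proof}
We first work in $M_n(C(\T))$, acting on $C(\T)^n$ with basis $\delta_1,\dots,\delta_n$. Let $z\in C(\T)$ be the identity function. For $j<n$, let $v_j$ exchange $\delta_j$ and $\delta_{j+1}$. Let $v_n$ send $\delta_n$ to $z\delta_1$ and $\delta_1$ to $z^{-1}\delta_n$. In each case the other basis vectors are fixed.

The vectors $d_{kn+j}=z^k\delta_j$, for $k\in\Z$ and $1\le j\le n$, are linearly independent over $\C$. The symmetry $v_j$ exchanges $d_m$ and $d_{m+1}$ whenever $m\equiv j\pmod n$, and fixes the remaining vectors. So the $v_l$ with $l\ne j$ permute the $C(\T)$-basis $d_{j+1},\dots,d_{j+n}$, which gives (b). Also $(v_n\cdots v_1)^Nd_1=d_{nN+1}$, whereas a shorter word sends $d_1$ to some $d_m$ with $m\le nN$. This gives (c).

Replace $v_j$ by $v_j\oplus1_{2^n-n}\in M_{2^n}(C(\T))$. This algebra embeds unitally in the CAR algebra, because $\T$ is a continuous image of the Cantor set. Properties (b) and (c) persist. Any state taking the value $1$ on $0\oplus1_{2^n-n}$ gives (a).
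\end{proof}

Put $I=E\sqcup(V\times\N)$. A vertex $x$ is \emph{incident} to the edges containing it and to the indices $(x,m)$. For each $i\in I$ we choose a C*-algebra $A_i$ on a Hilbert space $H_i$, a unit vector $\Omega_i$, and symmetries $v_{i,x}\in A_i$ fixing $\Omega_i$.
\begin{itemize}
\item For an edge $e$, fix an enumeration $e=\{x_1,\dots,x_n\}$. Let $A_e$ be the CAR algebra and let $v_{e,x_j}=v_j$ be as in Lemma \ref{gadget}. Let $(H_e,\Omega_e)$ be the GNS space and vector of a state as in (a).
\item For $i=(x,m)$, let $A_i=M_2$, $H_i=\C^2$, $\Omega_i=(1,0)$ and $v_{i,x}=\operatorname{diag}(1,-1)$. Let $w_i\in A_i$ exchange the two basis vectors.
\item If $x$ is not incident to $i$, put $v_{i,x}=1$.
\end{itemize}
On $\bigotimes_i(H_i,\Omega_i)$ we have commuting copies of the $A_i$, and the symmetries
\[
u_x=\bigotimes_{i\in I}v_{i,x}\qquad(x\in V).
\]
For $W\subseteq V$ define
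\begin{gather*}
E_W=\{e\in E:|e\cap W|\ge2\},\qquad I_W=E_W\sqcup(W\times\N),\\
B_W=C^*(1,\ A_i,\ u_x:\ i\in I_W,\ x\in W).
\end{gather*}
Let $B=B_V$. By linearity, $E_W$ is finite if $W$ is finite, and $|E_W|\le|W|$ otherwise. Every element of $B$ lies in $B_W$ for some countable $W$.

For finite $J\subseteq I$ put $A_J=\bigotimes_{i\in J}A_i$ and
\[
u_x^J=u_x\prod_{i\in J}v_{i,x}=\bigotimes_{i\notin J}v_{i,x}.
\]
This symmetry commutes with $A_J$. We shall repeatedly use the following observation.
\begin{itemize}
\item[($*$)] If $F\subseteq V$ and $E_F\subseteq J$, then each $i\notin J$ is incident to at most one vertex of $F$. In particular, the $u_x^J$ with $x\in F$ commute.
\end{itemize}

\begin{lemma}
Every $B_W$ is LM.
\end{lemma}

\begin{proof}
Take finite sets $F\subseteq W$ and $J$ with $E_F\subseteq J\subseteq I_W$. Choose $m$ such that $(x,m)\notin J$ for all $x\in F$. For $x\in F$, the symmetries $u_x^J$ and $w_{(x,m)}$ anticommute, so they generate a copy of $M_2$. By $(*)$ these copies commute with one another and with $A_J$.

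Hence $A_J$ and the $u_x$ with $x\in F$ lie in a subalgebra of $B_W$ isomorphic to the UHF algebra $A_J\otimes M_{2^{|F|}}$. Every finite set of generators of $B_W$ is covered in this way.
\end{proof}

Let $\tau$ be the unique tracial state of $B$. We regard $B$ as a subalgebra of $M=\pi_\tau(B)''$. Since $B$ is simple, nuclear and infinite-dimensional, $M$ is an injective II$_1$ factor. The algebra $B$ is generated by $|V|$ elements, and the $w_{(x,m)}$ are orthonormal in $L^2(M)$. So $B$ and $M$ both have density $|V|$.

The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) of Theorem \ref{hyper} are immediate. The next two propositions give the remaining ones.

\subsection*{Orientations give AM algebras}

\begin{prop}\label{positive}
If $E_W$ is orientable, then $B_W$ is AM.
\end{prop}

\begin{proof}
Let $c$ be an orientation of $E_W$. Choose $\e_e>0$, for $e\in E_W$, such that $\sum_{c(e)=x}\e_e<\infty$ for every $x$.

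Let $e\in E_W$. By Lemma \ref{gadget}(b) and (F2), there is a dense locally finite unital $*$-subalgebra $L_e\subseteq A_e$ containing $v_{e,x}$ for all $x\ne c(e)$. By (F3) there is a unitary $y_e\in A_e$ with
\[
\|y_e-1\|<\e_e,\qquad y_ev_{e,c(e)}y_e^*\in L_e.
\]
For $i\in W\times\N$ put $L_i=A_i$. For $x\in W$ put
\[
Y_x=\prod_{c(e)=x}y_e,\qquad\tilde u_x=Y_xu_xY_x^*.
\]
The product converges in norm. Let $L$ be the $*$-algebra generated by the $L_i$ with $i\in I_W$ and the $\tilde u_x$ with $x\in W$. Its closure contains each $A_i$ with $i\in I_W$, hence each $Y_x$, hence each $u_x$ with $x\in W$. So $L$ is dense in $B_W$.

To see that $L$ is locally finite, take finite sets $F\subseteq W$ and $J$ with $E_F\subseteq J\subseteq I_W$. The unital $*$-algebra $L_J$ generated by the $L_i$ with $i\in J$ is locally finite. For $x\in F$, let $Y_x^J$ be the product defining $Y_x$ with the factors indexed by $J$ omitted. By the choice of $L_e$ and $y_e$,
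\[
\tilde u_x=r_xt_x,\qquad\text{where }r_x\in L_J\text{ and }t_x=Y_x^Ju_x^J(Y_x^J)^*.
\]
The symmetry $t_x$ involves only tensor factors $i\notin J$ incident to $x$. By $(*)$, the $t_x$ with $x\in F$ commute with one another and with $L_J$. So together with $L_J$ they generate a locally finite algebra.

Every finite subset of $L$ lies in an algebra of this kind. Thus $B_W$ is AF, and it is AM by (F1).
\end{proof}

\subsection*{The tracial obstruction}
A nilpotent element $a\in M$ has trace zero. Indeed, let $q_k\in M$ be the projection onto $\ker a^k$, with $q_0=0$. The projections $r_k=q_k-q_{k-1}$ form a finite partition of $1$. Since $a$ maps $\ker a^k$ into $\ker a^{k-1}$, we have $r_kar_k=0$. Hence $\tau(a)=\sum_k\tau(r_kar_k)=0$.

\begin{prop}\label{negative}
If $E$ is not orientable, then every weakly dense $*$-subalgebra $L$ of $M$ contains a nonalgebraic element.
\end{prop}

\begin{proof}
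\emph{Step 1: choosing an edge.}
By Kaplansky's density theorem, there are contractions $b_{x,m}\in L$ with $\|b_{x,m}-u_x\|_2\to0$ as $m\to\infty$. Each element of $M$ is the $\|\cdot\|_2$-limit of a bounded sequence in $B$. So there is a countable set $W_x\ni x$ such that all $b_{x,m}$, for $m\in\N$, lie in the weak closure $M_x$ of $B_{W_x}$ in $M$.

The sets $E_{W_x}$ are countable. If every edge $e$ had a vertex $x\in e$ with $e\in E_{W_x}$, then choosing such a vertex would orient $E$. So there is an edge $e=\{x_1,\dots,x_n\}$ with
\begin{equation}\label{free}
W_{x_j}\cap e=\{x_j\}\qquad(1\le j\le n).
\end{equation}
Put $v_j=v_{e,x_j}$, $u'_j=u_{x_j}^{\{e\}}$ and $P=A_e'\cap M$. Linearity gives $E_e=\{e\}$. So by $(*)$ the $u'_j$ are commuting symmetries in $P$. Also $u_{x_j}=v_ju'_j$.

\emph{Step 2: extracting coefficients.}
The uniqueness of the trace on $A_e$ gives
\begin{equation}\label{product}
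\tau(ab)=\tau(a)\tau(b)\qquad(a\in A_e,\ b\in P).
\end{equation}
Hence multiplication, from the algebraic tensor product $A_e\odot P$ into $M$, preserves the tracial inner products. In particular it is injective.

The projections $p_j^\pm=(1\pm v_j)/2$ are nonzero and commute with $P$. So $p_j^+P+p_j^-P$ is a von Neumann algebra. By \eqref{free}, all the generators of $B_{W_{x_j}}$ other than $u_{x_j}$ lie in $P$. Also $u_{x_j}=p_j^+u'_j-p_j^-u'_j$. Hence $M_{x_j}\subseteq p_j^+P+p_j^-P$, and we can write
\[
b_{x_j,m}=p_j^+b^+_{j,m}+p_j^-b^-_{j,m},\qquad b^\pm_{j,m}\in P.
\]
The maps $b\mapsto p_j^\pm b$ are injective $*$-homomorphisms on $P$, so the $b^\pm_{j,m}$ are contractions. By \eqref{product},
\[
\|b_{x_j,m}-u_{x_j}\|_2^2=\tau(p_j^+)\|b^+_{j,m}-u'_j\|_2^2+\tau(p_j^-)\|b^-_{j,m}+u'_j\|_2^2.
\]
Thus the contractions $a_{j,m}=(b^+_{j,m}-b^-_{j,m})/2$ converge to $u'_j$ in $\|\cdot\|_2$, and
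\begin{equation}\label{linear}
b_{x_j,m}\in v_ja_{j,m}+P.
\end{equation}

\emph{Step 3: the longest word survives.}
Since the $u'_j$ are commuting symmetries,
\[
\lim_{m\to\infty}\tau\big((a_{n,m}\cdots a_{1,m})^2\big)=\tau\big((u'_n\cdots u'_1)^2\big)=1.
\]
Fix $m$ for which this trace is nonzero. Then $a=a_{n,m}\cdots a_{1,m}$ is not nilpotent. Put $b=b_{x_n,m}\cdots b_{x_1,m}\in L$.

Let $N\ge1$. Expanding by \eqref{linear} in $A_e\odot P$ gives
\[
b^k\in\mathcal S_N\odot P\quad(0\le k<N),\qquad
b^N\in(v_n\cdots v_1)^N\otimes a^N+\mathcal S_N\odot P.
\]
By Lemma \ref{gadget}(c), some linear functional $\varphi$ on $A_e$ vanishes on $\mathcal S_N$ and equals $1$ at $(v_n\cdots v_1)^N$. The map $\varphi\otimes\mathrm{id}$ kills $1,b,\dots,b^{N-1}$ and sends $b^N$ to $a^N\ne0$. Since $N$ was arbitrary, $b$ is not algebraic.
\end{proof}

This completes the proof of Theorem \ref{hyper}.

\subsection*{Choosing the hypergraph}
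Call a colouring of a box $X_1\times\dots\times X_n$ with colours $1,\dots,n$ \emph{good} if, for each $j$, every line in the $j$-th coordinate direction contains only countably many points of colour $j$. The following is a version of theorems of Sierpi\'nski and Kuratowski \cite{Si,Ku}. We include the proof.

\begin{lemma}\label{box}
\textup{(a)} If $|Z|\le\aleph_{n-1}$, then $Z^n$ has a good colouring.

\textup{(b)} The box $\omega_1\times\dots\times\omega_n$ has no good colouring.
\end{lemma}

\begin{proof}
(a) The case $n=1$ is trivial. Let $n>1$; we may assume $Z=\omega_{n-1}$. For $\alpha\in Z$ and $l\le n$, induction gives a good colouring $c_{\alpha,l}$ of $(\alpha+1)^{\{1,\dots,n\}\setminus\{l\}}$, using the colours other than $l$. Given a point of $Z^n$, let $\alpha$ be its largest coordinate and let $l$ be the first position where $\alpha$ occurs. Colour the point by applying $c_{\alpha,l}$ to its other coordinates.

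On a line in direction $j$, a point of colour $j$ has $l\ne j$. So its pair $(\alpha,l)$ is determined by the line. Since $c_{\alpha,l}$ is good, there are only countably many such points.

(b) Suppose there is a good colouring. We choose $z_n,z_{n-1},\dots,z_1$ in turn. Given $z_{j+1},\dots,z_n$, the set $\omega_1\times\dots\times\omega_j\times\{(z_{j+1},\dots,z_n)\}$ is a union of at most $\aleph_{j-1}$ lines in direction $j$. So it contains at most $\aleph_{j-1}$ points of colour $j$. Choose $z_j\in\omega_j$ different from the $j$-th coordinates of all these points. Then $(z_1,\dots,z_n)$ has no colour, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $V$ be the set of lines in the coordinate directions of the box
\[
R=\omega_1\times\dots\times\omega_{n-1}\times\kappa.
\]
Identify each point of $R$ with the set of the $n$ lines through it, and let $E$ be the family of these sets. Two distinct lines share at most one point, so $(V,E)$ is a linear hypergraph, and $|V|=\kappa$. Let $B$ be its algebra.

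Orientations of $E$ are the same as good colourings of $R$. By Lemma \ref{box}(b) there are none. Theorem \ref{hyper} gives (c).

A subset of $B$ of size at most $\aleph_{n-1}$ lies in some $B_W$ with $|W|\le\aleph_{n-1}$. Then $E_W\subseteq Z^n$ for some $Z\subseteq\kappa$ with $|Z|\le\aleph_{n-1}$. By Lemma \ref{box}(a), $E_W$ is orientable. Proposition \ref{positive} gives (a).

For $0<\alpha<\omega_1$, let $W_\alpha$ be the set of lines containing a point whose first coordinate is less than $\alpha$. A point of $E_{W_\alpha}$ lies on two such lines, and at least one of them is not in direction $1$. So its first coordinate is less than $\alpha$. Assigning to each point of $E_{W_\alpha}$ its line in direction $1$ is therefore an orientation, and $B_{W_\alpha}$ is AM. Every countable subset of $V$ lies in some $W_\alpha$. Hence $B=\bigcup_\alpha B_{W_\alpha}$, which proves (b).
\end{proof}

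\section{Proof of Theorem \ref{C}}

The use of projections meeting at small nonzero angles is inspired by \cite{BK}.

In $H=L^2[0,1]$ consider the subspaces $V_n=t^n\C[t]$, for $n\in\N$. They are dense and decreasing, and $\bigcap_nV_n=\{0\}$. The Gram--Schmidt process gives an orthonormal basis $(e_{n,k})_{k\in\N}$ of $H$ whose algebraic span is $V_n$. Let $p_{n,k}$ be the projection onto $\C e_{n,k}$.

Let $|X|=\aleph_2$ and $|Y|=\aleph_1$. We work in the C*-algebra of bounded functions from $X\times Y\times\N\times\N$ to the compact operators $\mathcal K(H)$. For $a\in\mathcal K(H)$, $x\in X$, $y\in Y$ and $n\in\N$, define
\[
a^x(x',y',n',k)=\delta_{x,x'}\,a,\qquad
q_{y,n}(x',y',n',k)=\delta_{y,y'}\,\delta_{n,n'}\,p_{n,k}.
\]
Let $A_N$ be the C*-algebra generated by all the $a^x$ and by the $q_{y,n}$ with $n\le N$. Let $A=\overline{\bigcup_NA_N}$. Clearly $\chi(A)=\aleph_2$.

\emph{Each $A_N$ is AF.}
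Since $V_N$ is dense, we may restrict the generators $a^x$ to operators $a$ supported on finite-dimensional subspaces of $V_N$. Take a finite set $G$ of generators of $A_N$, restricted in this way. All the operators $a$ occurring in $G$ are supported on one finite-dimensional subspace $H_0\subseteq V_N$. Since $H_0\subseteq V_n$ for $n\le N$, there is $k_0$ such that $e_{n,k}\perp H_0$ whenever $n\le N$ and $k\ge k_0$.

Evaluating $G$ at a point $(x,y,n,k)$ gives a tuple of finite-rank operators. Only finitely many such tuples occur up to unitary equivalence: only finitely many indices $x$ and $(y,n)$ occur in $G$, and for fixed $(x,y,n)$ all $k\ge k_0$ give equivalent tuples. So $C^*(G)$ has a finite separating family of representations with finite-dimensional images. It is therefore finite-dimensional, and $A_N$ is AF.

\emph{$A$ is not AF.}
Suppose $L$ is a dense locally finite $*$-subalgebra of $A$. Fix a rank-one projection $p\in\mathcal K(H)$. By (F3), there are projections $b_x,c_{y,n}\in L$ with
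\[
\|b_x-p^x\|<1,\qquad\|c_{y,n}-q_{y,n}\|<1.
\]
For each of these projections, fix a countable set of generators whose C*-algebra contains it. There are only $\aleph_1$ projections $c_{y,n}$. So we can choose $x\in X$ such that none of them uses a generator $a^x$. Then choose $y\in Y$ such that $b_x$ uses no generator $q_{y,n}$.

On the generators used by $b_x$, evaluation at $(x,y,n,k)$ does not depend on $n$ or $k$. So $b_x(x,y,n,k)$ is a fixed projection at distance less than $1$ from $p$. It is thus the projection onto $\C\xi$ for a unit vector $\xi$. Choose $n$ with $\xi\notin V_n$.

The generators used by $c_{y,n}$ take values in $\C p_{n,k}$ at $(x,y,n,k)$. So $c_{y,n}(x,y,n,k)$ is a projection in $\C p_{n,k}$ at distance less than $1$ from $p_{n,k}$, and hence equals $p_{n,k}$.

It follows that the spectrum of $b_xc_{y,n}b_x\in L$ contains $|\langle\xi,e_{n,k}\rangle|^2$ for every $k$. These numbers tend to zero, and infinitely many of them are nonzero because $\xi\notin V_n$. So the spectrum is infinite, contradicting local finiteness. \qed

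\section{Tensor products with the Jiang--Su algebra}\label{sec:Z}

Let $\mathcal Z$ be the Jiang--Su algebra. For infinite $X$, the algebra $A_{X,Y}=\bigotimes_XM_2\otimes\bigotimes_Y\mathcal Z$ is LM, and it is UHF exactly when $|Y|\le|X|$ \cite[Proposition 3.2]{FK}. Problem 3.3 of \cite{FK} asks whether it is AM when $|Y|>\max(|X|,\aleph_1)$.

\begin{prop}
If $X$ is infinite and $|Y|\le|X|^{\aleph_0}$, then $A_{X,Y}$ is AM.
\end{prop}

\begin{proof}
Identify $X$ with the tree of finite sequences from $X$. Its branches provide countably infinite sets $a_y\subseteq X$, for $y\in Y$, with pairwise finite intersections. Write $U_a=\bigotimes_aM_2$ for $a\subseteq X$, and write $\mathcal Z_y$ for the $y$-th copy of $\mathcal Z$.

By \cite{JS}, $U_{a_y}\otimes\mathcal Z_y$ is isomorphic to the CAR algebra. By (F2) it has a dense locally finite $*$-subalgebra $L_y$ containing $U_F$ for every finite $F\subseteq a_y$. The $L_y$, together with the $U_F$ for finite $F\subseteq X$, generate a dense $*$-subalgebra of $A_{X,Y}$. By (F1), it suffices to show that this subalgebra is locally finite.

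Take finite sets $F\subseteq X$ and $G\subseteq Y$, and finite-dimensional C*-subalgebras $D_y\subseteq L_y$ for $y\in G$. Enlarge $F$ so that the sets $a_y\setminus F$, for $y\in G$, are disjoint. Then enlarge $D_y$ inside $L_y$ so that it contains $U_{F\cap a_y}$. Now $D_y=U_{F\cap a_y}\otimes D'_y$ with $D'_y\subseteq U_{a_y\setminus F}\otimes\mathcal Z_y$. The finite-dimensional algebras $U_F$ and $D'_y$ commute. So they generate a finite-dimensional algebra, and it contains $U_F$ and every $D_y$.
\end{proof}

This answers the problem positively, for example, when $|X|=\aleph_0$ and $|Y|\le2^{\aleph_0}$, or when $|X|=\aleph_\omega$ and $|Y|=\aleph_{\omega+1}$. The case $|Y|>|X|^{\aleph_0}$ is not settled here.

\end{document}
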